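\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of the claim]}{\end{proof}}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\eps}{\varepsilon}
\newcommand{\boxp}{\mathbin{\square}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\title{Small regular subgraphs via gluing}
\author{Claude}
\date{Autonomous unpublished manuscript}

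\begin{document}

\maketitle

\begin{abstract}
How many edges force an $n$-vertex graph to contain an $s$-regular subgraph of bounded order? Random graphs show that $n^{2-2/s}$ edges are not enough. We prove that $n^{2-2/s+\eps}$ edges suffice for every odd $s\ge5$. This settles all open cases of a conjecture of Janzer, Sudakov and Tomon, and strengthens a recent theorem of Hunter, Janzer, Janzer and Sudakov on subgraphs of minimum degree $s$. For large odd $s$ we show that the regular subgraph can even be prescribed in advance, which proves a conjecture of Janzer for all but finitely many $s$.
\end{abstract}

\section{Introduction}\label{sec:intro}

For a graph $H$, let $\ex(n,H)$ be the largest number of edges that an $n$-vertex graph can have without containing $H$. A basic question is how the degrees of a bipartite $H$ govern this function. If $H$ is bipartite and $s$-regular, then a theorem of F\"uredi~\cite{Fu} (see also~\cite{AKS}) gives $\ex(n,H)=O(n^{2-1/s})$. In the other direction, for all $s\ge3$ and $t$ there is an $\eps>0$ for which the deletion method produces graphs with $n^{2-2/s+\eps}$ edges and no subgraph of average degree at least $s$ on at most $t$ vertices~\cite[Proposition~1.3]{JST}.

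Jiang and Newman~\cite[Problem~7.1]{JN} asked how many edges force an $s$-regular subgraph of bounded order. Janzer, Sudakov and Tomon conjectured that the random construction gives the right answer.

\begin{conjecture}[{\cite[Conjecture~3.2]{JST}}]\label{conj:JST}
For every integer $s\ge3$ and every $\eps>0$ there is a $t$ such that, for large $n$, every $n$-vertex graph of average degree at least $n^{1-2/s+\eps}$ has an $s$-regular subgraph on at most $t$ vertices.
\end{conjecture}

An earlier and stronger conjecture of Janzer asks for one regular graph that appears in every such host.

\begin{conjecture}[{\cite[Conjecture~6.3]{Jcycle}}]\label{conj:J}
For every odd $s\ge3$ and every $\eps>0$ there is an $s$-regular graph $H$ with $\ex(n,H)=O(n^{2-2/s+\eps})$.
\end{conjecture}

Write $F[r]$ for the $r$-blow-up of a graph $F$, and $\boxp$ for the Cartesian product. Janzer~\cite[Theorem~1.15]{Jcycle} proved that, for all $r\ge1$ and $k\ge2$,
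\begin{equation}\label{eq:blowup}
\ex(n,C_{2k}[r])\le n^{2-\frac1r+\frac1{k+r-1}+o(1)},
\end{equation}
which deals with all even $s$. He also proved the case $s=3$~\cite{Jcubic}, thereby disproving a conjecture of Erd\H{o}s and Simonovits. For odd $s\ge5$, only relaxations of Conjecture~\ref{conj:JST} were known. The version for average degree at least $s$ is due to Jiang and Newman~\cite{JN}, and was extended to real $s$ in~\cite{JST}. Very recently, Hunter, B.~Janzer, O.~Janzer and Sudakov~\cite{HJJS} proved the version for minimum degree at least $s$, and they raised the regular version again as an open problem. Our first result solves it.

\begin{theorem}\label{thm:main1}
Conjecture~\ref{conj:JST} holds for every odd $s\ge5$, and hence for every $s\ge3$.
\end{theorem}

For $r,k\ge2$, the graph
\[
H_{r,k}=C_{2k}[r]\boxp K_2
\]
is bipartite and $(2r+1)$-regular. Our second result shows that, when $r$ is large, no other graph is needed.

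\begin{theorem}\label{thm:main2}
There is an absolute constant $r_0$ such that the following holds. If $r\ge r_0$, $s=2r+1$ and $\eps>0$, then for all sufficiently large $k$,
\[
\ex(n,H_{r,k})=O(n^{2-2/s+\eps}).
\]
\end{theorem}

Thus Conjecture~\ref{conj:J}, previously known only for $s=3$, holds for all but finitely many $s$. We do not prove it for $5\le s<2r_0+1$, and we make no attempt to optimize $r_0$. It would be interesting to know whether one can take $r_0=2$.

Our approach is related to the work of Dong, Gao and Liu~\cite{DGL} on graph gluing. To find two copies of a graph that meet only in a prescribed root, they reserve a small set of vertices for every potential root and then find a structure that respects the reservations. In a similar spirit, we glue walks on the copies of $K_{r+1,r}$ into a closed walk with no accidental overlaps, and the vertices of this closed walk span a regular graph. Our argument also resembles their treatment of prisms, which originates in~\cite{GJLX}: we divide the $4$-cycles into thin and thick ones, and look for conflict-free cycles in an auxiliary graph built from the thin ones.

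The closest earlier argument is that of~\cite{HJJS}. It also distinguishes cases according to homomorphism counts with codegree restrictions, and finds either the product of a blown-up path with $K_2$ or one of two graphs containing $K_{r+1,r+1}$. These graphs have a few vertices of degree less than $s$, which are removed by a sunflower argument. That step gives no upper bound on the degrees, and so does not yield regular subgraphs. The main new ingredients here are Lemma~\ref{lem:glue}, which closes a structure up exactly, and Lemma~\ref{lem:widen}, which removes the need for graphs containing $K_{r+1,r+1}$.

\paragraph{Paper organization.} Section~\ref{sec:family} contains the gluing lemma, a counting lemma, and the proof of Theorem~\ref{thm:main1}. Theorem~\ref{thm:main2} is proved in Section~\ref{sec:single}.

\section{Proof of \texorpdfstring{Theorem~\ref{thm:main1}}{Theorem 1.3}}\label{sec:family}

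We first state two key lemmas and deduce Theorem~\ref{thm:main1} from them. Their proofs occupy the two subsections that follow.

Throughout the paper, $r\ge2$ is an integer, $s=2r+1$, and
\[
x=r+\tfrac12+\sigma\qquad\text{with }\sigma>0.
\]
For a host graph $G=(V,E)$ on $n$ vertices we put $q=n^{1/x}$, so that $n^{2-1/x}=q^{2x-1}$. We always assume that $n$ is large in terms of the other parameters, and logarithms are in base $2$ unless a base is shown. We write $f\lesssim g$ if $f\le q^{o(1)}g$ as $n\to\infty$, and $f\approx g$ if $f\lesssim g\lesssim f$. For a tuple $A$ of vertices, possibly with repetitions, $N(A)$ is its common neighborhood and $\deg(A)=|N(A)|$. Set
\[
\kappa(G)=\hom(K_{r,r},G)=\sum_{A\in V^r}\deg(A)^r,
\qquad
\lambda_\eta(G)=\sum_{\substack{A\in V^{r+1}\\ \deg(A)\ge q^\eta}}\deg(A)^r.
\]

An \emph{$i$-line} of a family $\cF\subseteq V^m$ is a maximal non-empty set of members of $\cF$ that agree outside coordinate $i$. We call $\cF$ \emph{$D$-rich} if it is non-empty and, for every $i$, each $i$-line has at least $D$ members. A \emph{$K_{a,b}$-family} is a set of tuples $(u_1,\dots,u_a,v_1,\dots,v_b)$ in which every $u_iv_j$ is an edge of $G$.

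\begin{lemma}[Gluing lemma]\label{lem:glue}
For every $\zeta>0$ there is a $t=t(r,\zeta)$ with the following property. If an $n$-vertex graph has an $n^\zeta$-rich $K_{r+1,r}$-family, then it has an $s$-regular subgraph on at most $t$ vertices.
\end{lemma}

Call an $n$-vertex bipartite graph $G$, with bipartition $(V_1,V_2)$, \emph{clean} if
\begin{itemize}
\item $e(G)\ge q^{2x-1}/6$ and $\Delta(G)\le Kq^{x-1}$, where $K=K(x)$ is the constant in the proof of Fact~\ref{fact:clean}, and
\item deleting any set of at most $e(G)/\log^2n$ edges leaves a graph $G'$ with $\kappa(G')\ge\kappa(G)/2$.
\end{itemize}
By two applications of convexity, a clean graph satisfies
\begin{equation}\label{eq:sid}
\kappa(G)\gtrsim q^{2rx-r^2}.
\end{equation}
Given $\delta>0$, an ordered pair $(u,v)\in V^2$ is \emph{heavy} if $\deg(u,v)>q^{x-2+\delta}$. We say that $G$ is \emph{$\delta$-thin} if
\[
\sum_{(u,v)\text{ heavy}}\deg(u,v)^2\le \frac{q^{4x-4}}{\log^{12}n}.
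\]

\begin{lemma}[Counting lemma]\label{lem:count}
Let $\delta>0$, $0<\eta\le\sigma$ and $k\ge4rx/\eta$. If $G$ is clean, $\delta$-thin and $H_{r,k}$-free, then
\[
\lambda_\eta(G)\ge\kappa(G)\,q^{r(x-r-\delta-\eta)}.
\]
\end{lemma}

We need three routine facts. The first is a variant of~\cite[Lemmas~2.9 and~2.10]{Jcubic}.

\begin{fact}\label{fact:clean}
Every graph with $m$ vertices and at least $2m^{2-1/x}$ edges, where $m$ is large, has a clean subgraph on $m^{\Omega(1)}$ vertices.
\end{fact}

\begin{proof}
Take a spanning bipartite subgraph with at least $m^{2-1/x}$ edges. By~\cite[Lemma~2.9]{Jcubic}, it has a subgraph $G_0$ on $n\ge m^{\Omega(1)}$ vertices with $e(G_0)\ge n^{2-1/x}/3$ and $\Delta(G_0)\le Kn^{1-1/x}$, where $K$ depends only on $x$. Put $M=2r\log n$, and let $G$ minimize $\kappa(G)/e(G)^M$ among the spanning subgraphs of $G_0$ with at least one edge. Since $\kappa(G)\ge1$ and $\kappa(G_0)\le 2^M$, we have $e(G)\ge e(G_0)/2$. By minimality, after deleting at most $e(G)/\log^2n$ edges, the value of $\kappa$ is still at least $(1-1/\log^2n)^M\kappa(G)\ge\kappa(G)/2$.
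\end{proof}

\begin{fact}\label{fact:rich}
If a non-empty family $\cF\subseteq V^m$ has at most $|\cF|/(2mD)$ $i$-lines for each $i$, then it has a $D$-rich subfamily.
\end{fact}

\begin{proof}
Repeatedly delete a line with fewer than $D$ remaining members. At most $|\cF|/2$ members are lost.
\end{proof}

\begin{fact}\label{fact:density}
Suppose that $\ex(n,H)=O(n^{2-1/\xi})$. If both parts of an $H$-free bipartite graph have at least $m$ vertices, then the edge density between them is $O(m^{-1/\xi})$.
\end{fact}

\begin{proof}
Average over all choices of $m$ vertices from each part.
\end{proof}

The next lemma provides the thinness required in Lemma~\ref{lem:count}.

\begin{lemma}\label{lem:thin}
Suppose that $\ex(n,H)=O(n^{2-1/\xi})$ with $\xi\ge2$, and that $0<\delta\le1/2$ satisfies $\xi(1-\delta)<x-1$. Then every clean $H$-free graph is $\delta$-thin.
\end{lemma}

\begin{proof}
Suppose that $G$ is a counterexample. By dyadic pigeonholing, there are a real $\theta\le1-\delta$, a vertex $v$, and a set $U$ in the same part as $v$, such that $q^{x-1-\theta}<\deg(u,v)\le2q^{x-1-\theta}$ for all $u\in U$ and $|U|q^{2(x-1-\theta)}\gtrsim q^{3x-4}$. Thus $|U|\gtrsim q^{x-2+2\theta}$. Each part of $G$ has at least $e(G)/\Delta(G)=\Omega(n)$ vertices, so we can extend $N(v)$ within its part to a set $W$ of size $\lceil Kq^{x-1}\rceil$. The density between $U$ and $W$ is $\Omega(q^{-\theta})$, and Fact~\ref{fact:density} gives
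\[
\min\{x-1,\,x-2+2\theta\}-\xi\theta\le o(1).
\]
The left side is non-increasing in $\theta$, and at $\theta=1-\delta$ it equals $x-1-\xi(1-\delta)>0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1} assuming Lemmas~\ref{lem:glue} and~\ref{lem:count}]
Choose $\sigma>0$ so small that $1/x>2/s-\eps$. By Fact~\ref{fact:clean}, it is enough to find an $s$-regular subgraph of bounded order in every large clean graph $G$. Put $\eta=\sigma/2$ and $\xi=r+1+\sigma$. By~\eqref{eq:blowup}, we can fix $k\ge4rx/\eta$ with $\ex(n,C_{2k}[r+1])=O(n^{2-1/\xi})$.

The graph $H_{r,k}$ is $s$-regular, and so is $C_{2k}[r+1]$ with a perfect matching removed. We may therefore assume that $G$ contains neither $H_{r,k}$ nor $C_{2k}[r+1]$. As $r\ge2$, we have $\xi<2r-1+2\sigma=2(x-1)$, so $G$ is $\frac12$-thin by Lemma~\ref{lem:thin}. Lemma~\ref{lem:count} now gives $\lambda_\eta(G)\ge\kappa(G)q^{\eta}$.

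Consider the $K_{r+1,r}$-family
\[
\cF=\{(A,B): A\in V^{r+1},\ \deg(A)\ge q^\eta,\ B\in N(A)^r\},
\]
which has size $\lambda_\eta(G)$. If $i$ is a coordinate of $A$, then there are at most $\kappa(G)\le q^{-\eta}|\cF|$ $i$-lines. If $i$ is a coordinate of $B$, then every $i$-line has at least $q^\eta$ members, so again there are at most $q^{-\eta}|\cF|$ of them. By Fact~\ref{fact:rich}, $\cF$ has a $q^{\eta/2}$-rich subfamily, and Lemma~\ref{lem:glue} completes the proof.
\end{proof}

\subsection{Proof of \texorpdfstring{Lemma~\ref{lem:glue}}{the gluing lemma}}

Let $\cF\subseteq V^s$ be a $D$-rich $K_{r+1,r}$-family, where $D=n^\zeta$. We call its members \emph{points}. A \emph{walk of type} $(w_1,\dots,w_L)$ is a sequence of points $\omega=(z_0,\dots,z_L)$ in which $z_{t-1}$ and $z_t$ lie on a common $w_t$-line for each $t$. We write $V(z)$ and $V(\omega)$ for the sets of vertices occurring in a point or in a walk. The walk is \emph{simple} if $|V(\omega)|=s+L$, that is, if $z_0$ has distinct entries and each step brings in a vertex not seen before. Walks along lines were used to find tight cycles in hypergraphs by Sudakov and Tomon~\cite{ST} and by Letzter~\cite{Le}. The walks in those papers may grow with $n$, whereas we need bounded length.

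Fix the sequence of coordinates $i_1,i_2,\dots$ whose odd terms run cyclically through the first $r+1$ coordinates and whose even terms run cyclically through the last $r$. It has period $P=2r(r+1)$. A \emph{$j$-path} is a simple walk of type $(i_1,\dots,i_j)$.

Our aim is to find points $z,z'$, a positive multiple $j'$ of $P$ bounded in terms of $r$ and $\zeta$, and $j'$-paths $\pi$ from $z$ to $z'$ and $\pi'$ from $z'$ to $z$, such that
\begin{equation}\label{eq:goal}
V(z)\cap V(z')=\varnothing\qquad\text{and}\qquad V(\pi)\cap V(\pi')=V(z)\cup V(z').
\end{equation}
To see that this suffices, follow $\pi$ and then $\pi'$, and list the incoming vertices as $a_1,b_1,\dots,a_{j'},b_{j'}$, with indices modulo $j'$. They are distinct by~\eqref{eq:goal}. At every moment, the current point consists of the latest $r+1$ of the $a_i$ and the latest $r$ of the $b_i$. Hence $a_i$ is adjacent to $b_{i-r},\dots,b_{i+r}$ for each $i$. Since $j'\ge s$, these edges form an $s$-regular graph on $2j'$ vertices.

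The \emph{random walk} of a given type starts at a uniformly random point, and at each step moves to a uniformly random point of the prescribed line. The transition matrix of each step is symmetric, and hence doubly stochastic. In particular, reversing a random walk gives the random walk of the reversed type. By richness, a random walk of bounded length is simple with probability $1-O(1/D)$.

For an integer $p\ge0$, a \emph{$p$-system} is a set $\cW$ of simple walks of one type $(w_1,\dots,w_L)$, in which every coordinate occurs, together with an integer $j$, such that $L,j=O(1)$ and the following hold. In (a) and (b), $\omega=(z_0,\dots,z_L)$ is the random walk of this type.
\begin{itemize}
\item[(a)] $\PP[\omega\in\cW]=\Omega(1)$.
\item[(b)] $\PP[\omega\in\cW\text{ and }z_L=y\mid z_0=z]\le D^{-p/2}$ for all points $y,z$.
\item[(c)] For every $\omega\in\cW$ and every $S\subseteq V\setminus V(\omega)$ with $|S|\le2^{-p}\log n$, there is a $j$-path that avoids $S$ and has the same first and last points as $\omega$.
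\end{itemize}
Here and in the rest of this subsection, the implied constants depend only on $r$ and $p$.

The set of all $P$-paths, with $j=P$, is a $0$-system. On the other hand, (a) and (b) give $n^sD^{-p/2}=\Omega(1)$, so there is no $p$-system for $p=\lfloor2s/\zeta\rfloor+1$. It is therefore enough to show that a $p$-system $(\cW,j)$ yields either a $(p+1)$-system or paths satisfying~\eqref{eq:goal} with $j'=O(1)$.

\paragraph{Reserving vertices.} Let $z$ be a point, let $m=O(1)$, and let $\Lambda$ be an $i_{m+1}$-line. Among the $m$-paths from $z$ to a point of $\Lambda$, choose a minimal subcollection $\cR(z,m,\Lambda)$ with the following property: every set of at most $\log n$ vertices that is avoided by one of these paths is also avoided by a member of $\cR(z,m,\Lambda)$. This is a representative family in the sense of Monien~\cite{Mo}. By minimality, each member avoids some set of at most $\log n$ vertices that meets all the other members. Bollob\'as's theorem~\cite{Bo} states that there can be at most $\binom{a+b}{a}$ pairs of sets $(A_i,B_i)$ with $|A_i|\le a$ and $|B_i|\le b$ such that $A_i\cap B_{i'}=\varnothing$ exactly when $i=i'$. Hence $|\cR(z,m,\Lambda)|\le(\log n)^{O(1)}$.

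Call $y\in\Lambda$ \emph{$(z,m)$-exceptional} if its entry in coordinate $i_{m+1}$ occurs in a member of $\cR(z,m,\Lambda)$. Each $i_{m+1}$-line contains at most $(\log n)^{O(1)}$ such points. The next claim lets a path move on from any other point, or wait there.

\begin{claim}\label{cl:step}
Let $y,y'$ be points of an $i_{m+1}$-line $\Lambda$, possibly equal, where $y'$ has distinct entries and $y$ is not $(z,m)$-exceptional. Let $V(y')\subseteq S$ and $|S|\le\log n$. If some $m$-path from $z$ to $y$ meets $S$ exactly in $V(y)$, then some $(m+1)$-path from $z$ to $y'$ meets $S$ exactly in $V(y')$.
\end{claim}

\begin{poc}
Some member of $\cR(z,m,\Lambda)$ avoids $S\setminus V(y)$. As $y$ is not exceptional, this member also avoids the entry of $y$ in coordinate $i_{m+1}$. So it meets $S$ only in the $s-1$ entries common to all points of $\Lambda$. The remaining entry of $y'$ lies in $S$, and is therefore new to this path. Now append $y'$.
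\end{poc}

\paragraph{Gluing two walks.} Let $\omega^*=(z_0,\dots,z_{2L})$ be the random walk of type $(w_1,\dots,w_L,w_L,\dots,w_1)$, with halves $\omega=(z_0,\dots,z_L)$ and $\omega'=(z_{2L},\dots,z_L)$. Let $\cE$ be the set of outcomes in which $\omega^*$ is simple and $\omega,\omega'\in\cW$. Given $z_L$, the two halves are independent and identically distributed. By the Cauchy--Schwarz inequality and (a),
\[
\PP[\cE]\ge\PP[\omega\in\cW]^2-O(1/D)=\Omega(1).
\]
Reversal preserves both $\cE$ and the distribution of $\omega^*$.

We try to follow the second half of $\omega^*$ by a path, waiting whenever the next direction is the wrong one. Set $t_j=L$. For $m\ge j$, put $t_{m+1}=t_m+1$ if $t_m<2L$ and step $t_m+1$ of $\omega^*$ is in coordinate $i_{m+1}$, and put $t_{m+1}=t_m$ otherwise. Let $j'$ be the first multiple of $P$ with $t_{j'}=2L$. Then $j'\le j+P(L+1)$, and the numbers $t_m$ depend only on $j$ and the type. For each $m$, the points $z_{t_m}$ and $z_{t_{m+1}}$ lie on a common $i_{m+1}$-line. For $j\le m<j'$, say that $\omega^*\in\cE$ \emph{fails at $m$} if $z_{t_m}$ is $(z_0,m)$-exceptional.

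\begin{claim}\label{cl:follow}
Let $j\le m\le j'$, and suppose that $\omega^*\in\cE$ does not fail before $m$. Let $S$ be a set of at most $2^{-p}\log n$ vertices with $V(z_L,\dots,z_{t_m})\subseteq S$ and $S\cap V(\omega)=V(z_L)$. Then some $m$-path from $z_0$ to $z_{t_m}$ meets $S$ exactly in $V(z_{t_m})$.
\end{claim}

\begin{poc}
Apply (c) to $S\setminus V(z_L)$, and then apply Claim~\ref{cl:step} a total of $m-j$ times.
\end{poc}

\noindent\textbf{Case 1.} For some $\omega^*\in\cE$, neither $\omega^*$ nor its reversal ever fails.

\medskip

Since $\omega^*$ is simple, $V(\omega)\cap V(\omega')=V(z_L)$. Claim~\ref{cl:follow} with $S=V(\omega')$ gives a $j'$-path $\pi$ from $z_0$ to $z_{2L}$ with $V(\pi)\cap V(\omega')=V(z_{2L})$. The set
\[
S'=V(\omega)\cup\bigl(V(\pi)\setminus V(z_{2L})\bigr)
\]
meets $V(\omega')$ exactly in $V(z_L)$. Applying Claim~\ref{cl:follow} to the reversal of $\omega^*$, we obtain a $j'$-path $\pi'$ from $z_{2L}$ to $z_0$ with $V(\pi')\cap S'=V(z_0)$. Also, $V(z_0)$ and $V(z_{2L})$ are disjoint, because the simple walk $\omega^*$ changes every coordinate. Thus~\eqref{eq:goal} holds.

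\medskip

\noindent\textbf{Case 2.} For every $\omega^*\in\cE$, either $\omega^*$ or its reversal fails.

\medskip

The failing outcomes have probability at least $\PP[\cE]/2$. So there is an $m$ such that, with probability $\Omega(1)$, the walk $\omega^*$ lies in $\cE$ and first fails at $m$. Put $t=t_m$. Let $\cW'$ consist of all simple walks $(z_0,\dots,z_t,y')$ in which $(z_0,\dots,z_t)$ is an initial segment of such an $\omega^*$ and the last step is in coordinate $i_{m+1}$. We check that $(\cW',m+1)$ is a $(p+1)$-system.

Property (a) holds since the extra step destroys simplicity with probability $O(1/D)$. For (b), double stochasticity gives
\[
\PP[(z_0,\dots,z_L)\in\cW\text{ and }z_t=y\mid z_0=z]\le D^{-p/2}
\]
for all $y$ and $z$. If a walk of $\cW'$ goes from $z$ to $y'$, then its point $z_t$ is one of the $(z,m)$-exceptional points on the $i_{m+1}$-line through $y'$. So the probability in (b) is at most $D^{-p/2}(\log n)^{O(1)}/D\le D^{-(p+1)/2}$.

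For (c), let $S$ be disjoint from a walk $(z_0,\dots,z_t,y')\in\cW'$, with $|S|\le2^{-p-1}\log n$. Claim~\ref{cl:follow} applies to $S\cup V(z_L,\dots,z_t,y')$. It gives an $m$-path from $z_0$ to $z_t$ that avoids both $S$ and the new entry of $y'$, and we append $y'$ to this path. This proves Lemma~\ref{lem:glue}.\qed

\subsection{Proof of \texorpdfstring{Lemma~\ref{lem:count}}{the counting lemma}}

We shall embed $H_{r,k}$ by means of the following result of Janzer.

\begin{lemma}[{\cite[Lemma~2.5]{Jcubic}}]\label{lem:janzer}
Let $k\ge2$, let $\cH$ be a graph with $m$ vertices and at least one edge, and let $\sim$ be a symmetric relation on $V(\cH)$. Suppose that, for all vertices $u$ and $v$, at most $\alpha\deg_{\cH}(v)$ neighbors $w$ of $v$ satisfy $u\sim w$. If $\alpha<(2^{20}k^3(\log m)^4m^{1/k})^{-1}$, then $\cH$ has a homomorphic cycle $X_1\cdots X_{2k}$ with $X_i\not\sim X_j$ for all $i\ne j$.
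\end{lemma}

Let $G$ be bipartite, and write its edges as $ab$ with $a\in V_1$ and $b\in V_2$. A \emph{layer graph} is a bipartite graph $\cH$, both of whose parts are copies of $E(G)^r$, such that whenever $(a_ib_i)_{i\le r}$ and $(a'_jb'_j)_{j\le r}$ are adjacent, all $a_ib'_j$ and $a'_jb_i$ are edges of $G$. A tuple of edges is \emph{degenerate} if its entries are not pairwise disjoint. For $X\in V(\cH)$, define
\[
\rho(X)=\max_{v\in V(G)}\bigl|\{Y\in N_{\cH}(X): Y\text{ is degenerate or covers }v\}\bigr|.
\]

\begin{lemma}\label{lem:layer}
Let $\eta>0$ and $k\ge\max\{2,4rx/\eta\}$. If $G$ has a layer graph $\cH$ with $e(\cH)>0$ and $\sum_X\rho(X)\lesssim q^{-\eta}e(\cH)$, then $G$ contains $H_{r,k}$.
\end{lemma}

\begin{proof}
Delete the degenerate vertices of $\cH$. Then, keeping the original values of $\rho$, repeatedly delete any vertex $X$ whose current degree is at most $q^{2\eta/3}\rho(X)$. At most $(1+q^{2\eta/3})\sum_X\rho(X)=o(e(\cH))$ edges are lost. Write $X\sim Y$ if $X$ and $Y$ cover a common vertex of $G$. The remaining graph has $m\le2q^{2rx}$ vertices, so $m^{1/k}\le2q^{\eta/2}$, and Lemma~\ref{lem:janzer} applies with $\alpha=2rq^{-2\eta/3}$.

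We obtain a cycle $X_1\cdots X_{2k}$ of pairwise vertex-disjoint matchings. The $V_1$-ends of the odd-indexed matchings and the $V_2$-ends of the even-indexed ones span a copy of $C_{2k}[r]$. The other ends span a second copy, and the matchings join corresponding vertices of the two copies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Write $\kappa=\kappa(G)$. Call a homomorphic $4$-cycle \emph{thick} if one of its diagonals is heavy, and \emph{thin} otherwise. Two edges $ab$ and $a'b'$ are \emph{compatible} if $aba'b'$ is a thin homomorphic $4$-cycle. For $X\in E(G)^r$, let $G_X$ be the graph formed by the edges compatible with every entry of $X$. Such neighborhood graphs of matchings were used for $K_{r,t}\boxp K_2$ in~\cite{PS,JMY}. We compare
\[
T=\sum_{X\in E(G)^r}e(G_X)^r\qquad\text{and}\qquad U=\sum_{X\in E(G)^r}\Delta(G_X)^r.
\]

\begin{claim}\label{cl:T}
We have $T\gtrsim\kappa\, q^{r(2x-r-2)}$.
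\end{claim}

\begin{poc}
For a walk $(a,b,a')$ in $G$, let $f(a,b,a')$ be the number of $b'$ for which $aba'b'$ is a thin homomorphic $4$-cycle. Put $\mu=q^{x-2}/\log^6n$, and call the walk \emph{poor} if $f(a,b,a')<\mu$. At most $2\mu n^2$ walks have $\deg(a,a')<2\mu$. Every other poor walk extends to at least $\mu$ thick cycles, and there are at most $2q^{4x-4}/\log^{12}n$ thick cycles. Hence at most $4q^{3x-2}/\log^6n$ walks are poor.

Put $d=q^{x-1}/\log^3n$. Delete every edge that has an end of degree less than $d$, and every edge that is the second edge of more than $d/(2r)$ poor walks. Only $O(q^{2x-1}/\log^3n)$ edges are deleted. Since $G$ is clean, the remaining graph $G'$ satisfies
\[
\sum_{A\in V_1^r}\deg_{G'}(A)^r=\kappa(G')/2\ge\kappa/4.
\]
Fix $A=(a_1,\dots,a_r)\in V_1^r$. If $b\in N_{G'}(A)$, then for at least $d/2$ vertices $a\in N_G(b)$ none of the walks $(a,b,a_i)$ is poor. Summing over the at most $\Delta(G)^r$ tuples $X$ whose $V_1$-ends form $A$, we get
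\[
\sum_Xe(G_X)=\sum_{b\in N_G(A)}\ \sum_{a\in N_G(b)}\ \prod_{i=1}^rf(a,b,a_i)\ge\deg_{G'}(A)\cdot\frac d2\cdot\mu^r.
\]
Apply convexity for each $A$ and sum over $A$. This gives
\[
T\gtrsim\kappa\,q^{r(x-1)+r^2(x-2)-r(r-1)(x-1)}=\kappa\,q^{r(2x-r-2)}.\qedhere
\]
\end{poc}

Next we bound $U$. The tuples $X$ with $\Delta(G_X)<q^\eta$ contribute at most $e(G)^rq^{r\eta}$. For any other $X$, let $v$ be a vertex of maximum degree in $G_X$, and let $u_1,\dots,u_r$ be the ends of the entries of $X$ that lie in the same part as $v$. Then $q^\eta\le\Delta(G_X)\le\deg(v,u_1,\dots,u_r)$. No pair $(v,u_i)$ is heavy, and the other end of the $i$th entry of $X$ lies in $N(v,u_i)$. So each tuple $(v,u_1,\dots,u_r)$ arises from at most $q^{r(x-2+\delta)}$ tuples $X$, and
\[
U\lesssim q^{r(2x-1+\eta)}+q^{r(x-2+\delta)}\lambda_\eta(G).
\]
By Claim~\ref{cl:T} and~\eqref{eq:sid}, $T\gtrsim q^{r(2x-1+2\sigma)}$, so the first term is $\lesssim q^{-r\eta}T$. Suppose that the lemma fails. Then Claim~\ref{cl:T} shows that the second term is also $\lesssim q^{-r\eta}T$.

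Let $\cH$ be the layer graph that joins $X$ to $Y$ when every entry of $X$ is compatible with every entry of $Y$. Then $e(\cH)=T$ and $\rho(X)\le r^2e(G_X)^{r-1}\Delta(G_X)$. By H\"older's inequality,
\[
\sum_{X\in V(\cH)}\rho(X)\le2r^2\,T^{1-1/r}U^{1/r}\lesssim q^{-\eta}e(\cH).
\]
Lemma~\ref{lem:layer} gives a copy of $H_{r,k}$, a contradiction.
\end{proof}

\section{A single regular graph}\label{sec:single}

The proof of Theorem~\ref{thm:main1} may end with a graph other than $H_{r,k}$ in two places. The graph $C_{2k}[r+1]$ served only to make the host thin, and we replace it by an induction on the exponent. To avoid the graph supplied by Lemma~\ref{lem:glue}, we look for a rich family of larger bicliques.

\begin{lemma}\label{lem:wide}
Let $\eta>0$ and $k\ge\max\{2,4rx/\eta\}$. If a bipartite graph $G$ has a $q^\eta$-rich $K_{r,2r}$-family, then it contains $H_{r,k}$.
\end{lemma}

\begin{proof}
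Write the members of the family $\cF$ as $(A,B,B')\in V^r\times V^r\times V^r$. Moving along a line does not change the part containing $A$, so we may assume that $A\in V_1^r$ for all members. By dyadic pigeonholing, there are $d\ge1$ and a set $\cI$ of pairs $(B,B')$, each with between $d$ and $2d$ completions in $\cF$, such that $d|\cI|\gtrsim|\cF|$.

Regard a pair $(A,B)$ as the tuple of edges $(a_ib_i)_{i\le r}$. Define a layer graph $\cH$ by joining $X=(A,B)$ in the first part to $Y=(A',B')$ in the second when $(B,B')\in\cI$ and both $(A,B,B')$ and $(A',B,B')$ lie in $\cF$. Then $e(\cH)\ge d^2|\cI|\gtrsim d|\cF|$.

Fix $X=(A,B)$ and $v\in V$, and let $g(X)$ be the number of $B'$ with $(A,B,B')\in\cF$. By richness, the proportion of these $B'$ that contain $v$ or have a repeated entry is at most $r^2q^{-\eta}$. The same holds for the completions $A'$ of any fixed $(B,B')$. Hence $\rho(X)\le4r^2q^{-\eta}d\,g(X)$. The numbers $g(X)$ sum to $|\cF|$ over the first part, and the second part is symmetric. So Lemma~\ref{lem:layer} applies.
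\end{proof}

Such a family is provided by the next lemma, which is the source of the constant $r_0$.

\begin{lemma}\label{lem:widen}
There is an absolute constant $r_0\ge6$ such that the following holds for $r\ge r_0$. Let $0<\eta<\min\{\sigma,1\}$, let $\xi=x+\frac14$, and suppose that $\ex(n,H)=O(n^{2-1/\xi})$. Consider a sequence of clean $H$-free graphs $G$ with $n\to\infty$ and
\begin{equation}\label{eq:many}
\hom(K_{r+1,r},G)\gtrsim\max\bigl\{\kappa(G)\,q^{r(x-r)-2},\ q^{x+(r+1)(x-1)+(r-1)\sigma}\bigr\}.
\end{equation}
Then infinitely many of these graphs have a $q^\eta$-rich $K_{r,2r}$-family.
\end{lemma}

\subsection{Proof of \texorpdfstring{Theorem~\ref{thm:main2}}{Theorem 1.4}}

Fix $r\ge r_0$. Call a real $x>0$ \emph{admissible} if $\ex(n,H_{r,k})=O(n^{2-1/x})$ for all large $k$. Every $x\ge s$ is admissible by F\"uredi's theorem. It therefore suffices to prove that $x=r+\frac12+\sigma$, with $\sigma>0$, is admissible whenever $\xi=x+\frac14$ is.

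Put $\eta=\min\{\sigma,1\}/(2r)$, and take any $k\ge4rx/\eta$ with $\ex(n,H_{r,k})=O(n^{2-1/\xi})$. Suppose that $\ex(n,H_{r,k})$ is not $O(n^{2-1/x})$. Fact~\ref{fact:clean} gives a sequence of clean $H_{r,k}$-free graphs $G$ with $n\to\infty$. By~\eqref{eq:sid}, after passing to a subsequence we have $\kappa(G)\approx q^{2rx-r^2+\beta}$ for a constant $\beta\ge0$. Set
\[
\delta=\frac{\min\{3,\ \beta+\sigma\}}{2r}.
\]

\begin{claim}
All but finitely many of the graphs $G$ are $\delta$-thin.
\end{claim}

\begin{poc}
If $\delta=3/(2r)$, then $\xi\delta>5/4$, so $\xi(1-\delta)<x-1$ and Lemma~\ref{lem:thin} applies. Now let $\delta=(\beta+\sigma)/(2r)$. If $G$ is not $\delta$-thin, then
\[
\sum_{A\in V^r}\deg(A)^2=\sum_{u,v\in V}\deg(u,v)^r\gtrsim q^{4x-4+(r-2)(x-2+\delta)}=n^rq^{2x-2r+(r-2)\delta}.
\]
By convexity, $\kappa(G)\gtrsim q^{2rx-r^2+r(r-2)\delta/2}$. This is impossible for large $n$, because $r\ge6$ implies $r(r-2)\delta/2\ge\beta+\sigma$.
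\end{poc}

Lemma~\ref{lem:count} now yields
\[
\hom(K_{r+1,r},G)\ge\kappa(G)\,q^{r(x-r)-r(\delta+\eta)}\approx q^{3rx-2r^2+\beta-r(\delta+\eta)}.
\]
We have $r(\delta+\eta)\le\min\{2,\beta+\sigma\}$ and
\[
3rx-2r^2=x+(r+1)(x-1)+(2r-2)\sigma,
\]
so~\eqref{eq:many} holds. By Lemmas~\ref{lem:widen} and~\ref{lem:wide}, some graph of the sequence contains $H_{r,k}$. This contradiction proves Theorem~\ref{thm:main2}.\qed

\subsection{Proof of \texorpdfstring{Lemma~\ref{lem:widen}}{Lemma 3.2}}

We first pass to a family of copies of $K_{r+1,r}$ in which all extension counts are nearly constant. We then show that either the side of size $r$ can be doubled, or one of the links of the family is too dense to be $H$-free. The first step uses a standard uniformization; see~\cite{ANSTV} for stronger statements.

\begin{fact}\label{fact:uniform}
For fixed $m$, every non-empty $\cS_0\subseteq V^m$ has a subset $\cS$ with $|\cS|\ge|\cS_0|/(\log n)^{O(1)}$ and the following property. For each set $I$ of coordinates, the non-empty fibers of the projection of $\cS$ to $I$ have the same size up to a factor $(\log n)^{O(1)}$.
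\end{fact}

\begin{proof}
Classify the members of $\cS_0$ by the dyadic ranges $[d_I,2d_I)$ that contain the sizes of their $2^m$ fibers, and let $\cS_1$ be a largest class. It meets at most $|\cS_0|/d_I$ of the $I$-fibers. Repeatedly delete from $\cS_1$ any $I$-fiber with fewer than $d_I|\cS_1|/(2^{m+1}|\cS_0|)$ remaining members. At least half of $\cS_1$ survives.
\end{proof}

We pass to subsequences freely, so that all exponents below converge. Write $\hom(K_{r+1,r},G)\approx q^F$. By dyadic pigeonholing, there are a constant $c\ge0$ and a set $\cB\subseteq V^r$ such that $\deg(\mathbf b)\approx q^c$ for all $\mathbf b\in\cB$, and $|\cB|q^{(r+1)c}\approx q^F$. Since $\kappa(G)\gtrsim|\cB|q^{rc}$, it follows from~\eqref{eq:many} and~\eqref{eq:sid} that
\begin{equation}\label{eq:cF}
c\ge r(x-r)-2=\frac r2+r\sigma-2,\qquad F\ge3rx-2r^2-2\ge r^2+\frac{3r}2-2.
\end{equation}

Let $M$ be large in terms of $r$ and $x$. Apply Fact~\ref{fact:uniform} to $\{(\mathbf a,\mathbf b):\mathbf b\in\cB,\ \mathbf a\in N(\mathbf b)^M\}$ to obtain $\cS$, and name its coordinates $a_1,\dots,a_M,b_1,\dots,b_r$. For a set $I$ of coordinates, define $h(I)$ so that the projection of $\cS$ to $I$ has size $\approx q^{h(I)}$. Put $h(I\mid J)=h(I\cup J)-h(J)$; commas will denote unions. By uniformity, every member of the projection to $J$ has $\approx q^{h(I\mid J)}$ extensions in the projection to $I\cup J$. Consequently $h(I\mid J)$ is non-negative, and does not increase when $J$ is enlarged. Thus $h$ obeys the basic rules of entropy.

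Write $B=\{b_1,\dots,b_r\}$. We have $h(a_i\mid B)\le c$ for each $i$, while $|\cS|\approx|\cB|q^{Mc}$. Therefore
\begin{equation}\label{eq:indep}
h(B)=F-(r+1)c,\qquad h(I\mid B)=|I|c\quad\text{for all }I\subseteq\{a_1,\dots,a_M\}.
\end{equation}
Order $B$ greedily, so that $b_{t+1}$ maximizes $h(b\mid b_1,\dots,b_t)$ among the remaining coordinates $b$. Then
\[
y_t=h(b_{t+1}\mid b_1,\dots,b_t)\qquad(1\le t\le r-1)
\]
is non-increasing in $t$. Let $B^-=B\setminus\{b_r\}$.

Color each $r$-subset $I$ of $\{a_1,\dots,a_M\}$ by $\lfloor r\,h(I,B^-)\rfloor$. The number of colors is at most $2r^2x+1$, so Ramsey's theorem gives an $(r+1)$-set all of whose $r$-subsets have the same color. Say this set is $A=\{a_1,\dots,a_{r+1}\}$. Note that $h(A,B)=F$. Put $A_i=A\setminus\{a_i\}$ and
\begin{equation}\label{eq:J}
J_i=h(a_i\mid A_i,B^-)-c=h(b_r\mid A_i,B^-)-h(b_r\mid A,B^-),
\end{equation}
where the second equality uses $h(a_i\mid A_i,B)=c$. By the choice of $A$, the numbers $J_i$ differ from one another by at most $1/r$.

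\medskip

\noindent\textbf{Case 1.} $J_i\le(c-1)/r$ for every $i$.

\medskip

Let $\cP$ be the projection of $\cS$ to $A\cup B$, and put $\gamma=h(B\mid A)/r$. The sum of $\deg(\mathbf a)^r$ over all $\mathbf a\in V^{r+1}$ is $\approx q^F=q^{h(A)+r\gamma}$. By Markov's inequality, at least half of the tuples $\mathbf a$ in the projection to $A$ satisfy $\deg(\mathbf a)\lesssim q^\gamma$. Call these tuples \emph{typical}. Their existence shows that $h(b_j\mid A)\le\gamma$ for all $j$, and since $h(B\mid A)=r\gamma$, this forces $h(b_r\mid A,B^-)=\gamma$. The bound on $\Delta(G)$ gives
\[
F\le h(A,b_1)+(r-1)\gamma\le x+(r+1)(x-1)+(r-1)\gamma,
\]
so $\gamma\ge\sigma$ by~\eqref{eq:many}.

Consider the $K_{r+1,2r}$-family
\[
\cT=\bigl\{(\mathbf a,v_1,\dots,v_{2r}):\mathbf a\text{ is typical and }(\mathbf a,v_1,\dots,v_{r-1},v_j)\in\cP\text{ for all }r\le j\le2r\bigr\}.
\]
Its size is $\approx q^{F+r\gamma}=q^{h(A)+2r\gamma}$. In the direction of any $v_j$, the number of lines is $\lesssim q^{h(A)+(2r-1)\gamma}\lesssim q^{-\sigma}|\cT|$. In the direction of $a_i$, by~\eqref{eq:indep} and~\eqref{eq:J}, the number of lines is
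\[
\lesssim q^{h(A_i,B)+r\,h(b_r\mid A_i,B^-)}=q^{F-c+r(\gamma+J_i)}\lesssim q^{-1}|\cT|.
\]
By Fact~\ref{fact:rich}, $\cT$ has a $q^\eta$-rich subfamily. Fixing the value of $a_{r+1}$ in this subfamily gives a $q^\eta$-rich $K_{r,2r}$-family, as required.

\medskip

\noindent\textbf{Case 2.} $J_i>(c-1)/r$ for some $i$.

\medskip

We show that this case cannot occur when $r$ is large. From now on, $O(\cdot)$ hides only absolute constants. All the $J_i$ are at least $(c-2)/r>0$, and hence
\[
y_{r-1}\ge h(A\mid B^-)-h(A\mid B)\ge\sum_{i=1}^{r+1}h(a_i\mid A_i,B^-)-(r+1)c=\sum_{i=1}^{r+1}J_i\ge c-2.
\]
Put $u_t=h(a_1\mid b_1,\dots,b_t)$, so that $x-1\ge u_1\ge\dots\ge u_r=c$. For $1\le t\le r-1$, let $z_t=\min\{u_t,y_t\}$. The sequence $z_t$ is non-increasing, and $z_t\ge c-2$.

Fix values of $b_1,\dots,b_t$ that occur in $\cS$. The possible pairs of values of $a_1$ and $b_{t+1}$ form a bipartite subgraph of $G$. Its parts have sizes $\approx q^{u_t}$ and $\approx q^{y_t}$, and it has $\approx q^{y_t+u_{t+1}}$ edges. Since it is $H$-free, Fact~\ref{fact:density} gives
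\begin{equation}\label{eq:link}
z_t\le\xi(u_t-u_{t+1}).
\end{equation}
Write $c=r/2+w$. Summing~\eqref{eq:link} over $t$, we obtain
\begin{equation}\label{eq:sum}
(r-1)\Bigl(\frac r2+w-2\Bigr)\le\sum_{t=1}^{r-1}z_t\le\xi(x-1-c)=\xi\Bigl(\frac{r-1}2+\sigma-w\Bigr).
\end{equation}
From~\eqref{eq:cF} and $c\le x-1$ we get $\sigma\le1$, so $\xi\le r+2$. Then~\eqref{eq:sum} gives $(2r+1)w\le4r-1$. Together with $w\ge r\sigma-2$, this shows that $|w|\le2$ and $\sigma\le4/r$. As $\xi=r+\frac34+\sigma$, the upper bound in~\eqref{eq:sum} becomes
\begin{equation}\label{eq:zsum}
\sum_{t=1}^{r-1}z_t\le\frac{r^2}2-rw-\frac r8+O(1).
\end{equation}
On the other hand, \eqref{eq:cF} and~\eqref{eq:indep} give
\begin{equation}\label{eq:ysum}
\sum_{t=1}^{r-1}y_t=h(B)-h(b_1)\ge F-(r+1)c-x\ge\frac{r^2}2-rw-O(1).
\end{equation}

\begin{claim}\label{cl:gap}
We have $\sum_{t=1}^{r-1}(y_t-z_t)=O(1)$.
\end{claim}

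\begin{poc}
By~\eqref{eq:zsum}, the numbers $z_t-(c-2)$ sum to at most $(\frac{19}8-2w)r+O(1)\le7r$. They are non-negative and non-increasing, so
\[
z_t\le c-2+7r/t.
\]
By~\eqref{eq:link}, we also have
\[
u_t\ge c+(r-t)\frac{c-2}{\xi},\qquad\text{where}\quad\frac{c-2}\xi=\frac12-O(1/r)\ge\frac13.
\]
If $22\le t\le r-22$, then $t(r-t)\ge21r$ for large $r$. The two bounds then give $z_t<u_t$, and so $y_t=z_t$. If $t<22$, then $u_t\ge r-O(1)$ and $y_t\le x$, so $y_t-z_t=O(1)$. If $t>r-22$, then $y_t\le y_{r-22}=z_{r-22}\le c+O(1)$, and again $y_t-z_t=O(1)$.
\end{poc}

By~\eqref{eq:zsum} and~\eqref{eq:ysum}, the sum in Claim~\ref{cl:gap} is at least $r/8-O(1)$. This is a contradiction once $r$ exceeds an absolute constant, and Lemma~\ref{lem:widen} follows.\qed

\end{document}
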